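# EULER PRODUCTS OF DEGREE TWO AND THE RIGIDITY OF THE CONDUCTOR

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hecke's functional equation has solutions for every real conductor $q\ge4$, whereas the conductor of an Euler product is expected to be an integer. We prove that the Euler products of degree two, taken over all gamma factors at once, have only countably many conductors. In particular, the conductor is constant in continuous families of degree two in the Selberg class, as Sarnak's rigidity conjecture predicts. We also determine how many Euler factors are needed to restore Hecke's finiteness theorem. With factors prescribed at a finite set $S$ of primes, the transition between finite and infinite dimension occurs at $q\prod_{p\in S}(1-1/p)^2=4$.

## 0. Introduction

In [He], Hecke found that the Dirichlet series satisfying a functional equation of degree two and conductor $q$ behave in two very different ways. For $q\le4$, they form a finite-dimensional space, and they exist only for special values of $q$. For $q>4$, the fundamental domain of the associated group reaches the real axis along an arc. The space of solutions is then infinite-dimensional, and no value of $q$ is preferred.

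An Euler product is supposed to remove this freedom. The conductor conjecture asserts that $q$ is an integer for all functions in the Selberg class $\mathcal S$. Sarnak's rigidity conjecture asserts that the only continuous families in $\mathcal S$ come from vertical shifts of primitive factors, so that $q$ cannot move (cf. [KP1], [Pe]).

In degree less than two, the class $\mathcal S$ is completely known [KP2]. In degree two, the case $q=1$ is settled in [KP3], and many values $q<4$ are excluded in [KPR]. The method of [KPR] does not use the Euler product, and therefore cannot exclude any $q\ge4$. Likewise, the Euler products on Hecke's groups $G(\lambda)$ are described in [KMPSW] only for $q=\lambda^2\le4$.

For integral conductors, Conrey and Farmer [CF] showed that a few Euler factors can replace Weil's twists at some small levels; see also [FW], [Z]. Recently Booker, Lee and Zubrilina [BLZ] proved a finiteness theorem for Euler products of newform shape with fixed integral level, weight and growth exponent. As far as we know, there has been no restriction on the set of conductors $q>4$ itself.

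Sections 1–3 are devoted to the following question:

(i) *Can the conductor of an Euler product of degree two vary?*

Theorem 3.2 shows that it cannot: **only countably many real numbers are conductors of such products.** The gamma factors are arbitrary and are not fixed in advance. The coefficients are only assumed to be multiplicative and of polynomial growth. Under uniform bounds, the conductors form a discrete set.

The proof restricts the modular relation to a short segment near the boundary of the half-plane. In an exponentially weighted norm, the dual series and all indices that are not prime powers contribute only compact terms. The prime powers are sparse enough to be controlled by the segment. Hence each Euler product lies in a finite-dimensional complex analytic space of solutions, on which $q$ is a holomorphic function. We then show that $q$ cannot take non-real values there.

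Section 4 treats a second question:

(ii) *How many Euler factors are needed to compensate for a large conductor?*

Put $\delta=\prod_{p\in S}(1-1/p)$. Theorem 4.2 shows that the solutions with prescribed Euler factors at $S$ form a finite-dimensional space if $q\delta^2<4$. For Hecke's gamma factor, they form an infinite-dimensional one if $q\delta^2>4$.

The inequality $\delta<2/\sqrt q$, and its use through a Vandermonde matrix, appear in [BLZ, §2] for holomorphic forms of integral level. The first half of Theorem 4.2 extends that observation to all conductors and gamma factors. The second half is the new point: the inequality is sharp. Consequently a converse theorem of Conrey–Farmer type at level $N$ must use exponentially many primes in terms of $\sqrt N$.

We do not prove that the countably many conductors are integers, nor the full rigidity conjecture in degree two. The borderline case $q\delta^2=4$ is also left open.

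## 1. Functional equations and modular relations

**1.1. Conventions.** We work in the right half-plane, with coordinate $z=x+iy$. Powers and logarithms have their principal values. For $q>0$ put $K=q/4\pi^2$.

A *gamma factor* is a function
$$
\gamma(s)=\prod_{j=1}^m\lambda_j^{-\lambda_js}\,\Gamma(\lambda_js+\mu_j),\qquad \lambda_j>0,\quad \sum_j\lambda_j=1,\quad \mu_j\in\mathbf C .
$$
Objects attached to the dual side of a functional equation carry an asterisk.

**1.2. Definition.** *A solution of conductor $q$ is a pair of Dirichlet series $F=\sum a_nn^{-s}$, $F^*=\sum a_n^*n^{-s}$ with coefficients of polynomial growth and the following properties. For some gamma factors $\gamma,\gamma^*$, the functions*
$$
\Lambda(s)=K^{s/2}\gamma(s)F(s),\qquad \Lambda^*(s)=K^{s/2}\gamma^*(s)F^*(s),
$$
*multiplied by a suitable non-zero polynomial, extend to entire functions of finite order. Moreover, for some $\omega\in\mathbf C^\times$,*
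$$
\Lambda(s)=\omega\Lambda^*(1-s).\tag{1.1}
$$
*The solution is entire if $\Lambda$ is entire. It is Eulerian if $a_1=a_1^*=1$ and both sequences are multiplicative.*

**1.3. Examples.** Let $F\in\mathcal S$ have degree two and factor $Q^s\prod\Gamma(\lambda_js+\mu_j)$. Its conductor is $q=(2\pi)^2Q^2\prod\lambda_j^{2\lambda_j}$, so this factor equals $K^{s/2}\gamma(s)$. Taking for $F^*$ the series with conjugate coefficients, we get an Eulerian solution of conductor $q$.

A modular form of weight $k$ on $G(\lambda)$ with coefficients of polynomial growth gives, after a shift of $s$, a solution with $q=\lambda^2$ and $\gamma=\gamma^*=\Gamma(s+\frac{k-1}2)$; see [He].

**1.4. The operator attached to a gamma factor.** Put
$$
\kappa=\frac12+\sum_j\Big(\mu_j-\frac12\Big),\qquad C_\gamma=(2\pi)^{(m-1)/2}\prod_j\lambda_j^{\mu_j-1/2},\qquad R(s)=\frac{\gamma(s-\kappa)}{C_\gamma\Gamma(s)} .
$$
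By Stirling's formula, $R(s)=1+O(1/|s|)$ in a half-plane $\operatorname{Re}s\ge\sigma_0$. Choose $\sigma_0>0$ so large that $|R-1|\le1/2$ there. Then $R-1$ and $R^{-1}-1$ belong to the Hardy space $H^2$ of this half-plane. By the Paley–Wiener theorem,
$$
R(s)=1+\int_1^\infty r(t)t^{-s}\frac{dt}t,\qquad R(s)^{-1}=1+\int_1^\infty \tilde r(t)t^{-s}\frac{dt}t
$$
with $r,\tilde r\in L^2([1,\infty),t^{-2\sigma_0}dt/t)$. In particular, both integrals converge absolutely for $\operatorname{Re}s>\sigma_0$.

All this holds uniformly when $(\lambda_j,\mu_j)$ varies in a small *complex* neighbourhood of the given point, subject to $\sum\lambda_j=1$. The function $R-1$ is then bounded in $H^2$ and pointwise holomorphic in the parameters. Hence $r$, as an element of the above $L^2$-space, depends holomorphically on them.

For a sequence $u=(u_n)_{n\ge1}$, put
$$
f_u(z)=\sum_nu_ne^{-nz},\qquad \Theta_u(z)=f_u(z)+\int_1^\infty r(t)f_u(tz)\frac{dt}t .\tag{1.2}
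$$
Suppose that $f_u$ converges for $\operatorname{Re}z>\alpha\ge0$. Then $\Theta_u$ is holomorphic there, and both functions are $O(e^{-\operatorname{Re}z})$ for $\operatorname{Re}z\ge\alpha'>\alpha$. The identity $R\cdot R^{-1}=1$ is a convolution identity for $r$ and $\tilde r$, and Fubini's theorem gives
$$
f_u(z)=\Theta_u(z)+\int_1^\infty\tilde r(t)\Theta_u(tz)\frac{dt}t .\tag{1.3}
$$
We write $\Theta^*_u$ when $\gamma^*$ is used in place of $\gamma$.

**1.5. Proposition.** *Given a solution, put $u_n=a_nn^\kappa$ and $u_n^*=a_n^*n^{\kappa^*}$. Then, for $\operatorname{Re}z>0$,*
$$
\begin{aligned}
\Theta_u(z)&=c\,z^{-w}\,\Theta^*_{u^*}\Big(\frac1{Kz}\Big)+P(z),\\
\Theta^*_{u^*}(z)&=c^*z^{-w}\,\Theta_u\Big(\frac1{Kz}\Big)+P^*(z).
\end{aligned}\tag{1.4}
$$
*Here $w=1+\kappa+\kappa^*$, and the constants $c,c^*$ depend continuously on $K$, $\omega$ and the gamma factors. The functions $P,P^*$ are finite sums of terms $b\,z^{-\rho}(\log z)^j$, and they vanish if the solution is entire.*

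**Proof.** It suffices to take $z>0$. Let
$$
\theta(z)=\frac1{2\pi i}\int\gamma(s)F(s)z^{-s}\,ds,
$$
where the vertical line of integration lies far to the right. Replacing $s$ by $s-\kappa$, we find $\theta(z)=C_\gamma z^\kappa\Theta_u(z)$.

The function $\Lambda$ decays exponentially on lines far to the right and, by (1.1), on lines far to the left. By the Phragmén–Lindelöf principle, it decays faster than any power in the strip between them, so we may move the contour to the left. Using (1.1), we obtain
$$
\theta(z)=\omega K^{-1/2}z^{-1}\theta^*(1/Kz)+(\text{a finite sum of residues}).
$$
This is the first relation, with $c=\omega K^{-1/2-\kappa^*}C_{\gamma^*}/C_\gamma$. The second follows by symmetry.

**1.6. Three classical facts.** For a set $E$ of positive integers, put
$$
D^+(E)=\lim_{L\to\infty}\ \sup_n\frac{\#(E\cap[n,n+L])}L .
$$

(A) *The Ingham–Kahane inequality* ([Ka], [KL]). If $\ell>\pi D^+(E)$, then for all square-summable $(c_n)$,
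$$
\sum_{n\in E}|c_n|^2\le C(E,\ell)\int_{-\ell}^\ell\Big|\sum_{n\in E}c_ne^{-iny}\Big|^2dy .
$$

(B) *Fabry's gap theorem* ([Le]). If $E$ has density zero and $\sum_{n\in E}c_ne^{-nz}$ has finite abscissa of convergence $\alpha$, then every point of the line $\operatorname{Re}z=\alpha$ is singular.

(C) A bounded holomorphic function in a closed half-plane that decays exponentially along one of the two boundary rays vanishes identically. Indeed, its logarithmic integral diverges.

Denote by $\mathcal P$ the set of prime powers $p^j$, $j\ge1$. Then $D^+(\mathcal P)=0$. To see this, fix a finite set $S$ of primes. An interval of length $L$ contains $O_S(1+\log L)$ powers of primes in $S$, and all other prime powers are coprime to $S$. Thus $D^+(\mathcal P)\le\prod_{p\in S}(1-1/p)$, which can be made arbitrarily small.

## 2. The analytic space of solutions

**2.1. Restriction to a segment.** For $\alpha>0$, let $\mathcal H_\alpha$ be the Hilbert space of sequences with norm
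$$
\|u\|_\alpha^2=\sum_n|u_n|^2e^{-2\alpha n},
$$
and let $\mathcal H_\alpha(E)$ be the subspace of sequences supported on $E$. For $\alpha<\alpha'$, the inclusion $\mathcal H_\alpha\to\mathcal H_{\alpha'}$ is compact, of norm $e^{-(\alpha'-\alpha)}$.

If $Y$ is a vertical segment of length $L$ on the line $\operatorname{Re}z=x$, then Parseval's identity gives, for $t\ge1$,
$$
\int_Y|f_u(tz)|^2|dz|\le(L+2\pi)\,\|u\|_{tx}^2 .\tag{2.1}
$$

Fix positive numbers $K_0,\varepsilon,\ell$ with
$$
K_0(\varepsilon^2+\ell^2)<1,\tag{2.2}
$$
and put $I=\{\varepsilon+iy:|y|\le\ell\}$. Below, $K$ is a complex number close to $K_0$, and the gamma factors have complex parameters as in 1.4.

**2.1.1. Lemma.** *(a) For $u\in\mathcal H_\varepsilon$, the function $\Theta_u$ has boundary values in $L^2(I)$. The operator $u\mapsto(\Theta_u-f_u)|_I$ is compact.*

*(b) For $u\in\mathcal H_\varepsilon$, the function $z^{-w}\Theta^*_u(1/Kz)$ is holomorphic near $I$. Its restriction defines a compact operator $\mathcal H_\varepsilon\to L^2(I)$.*

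*(c) Both operators depend holomorphically on $K$, $w$ and the gamma factors.*

*(d) If $\ell>\pi D^+(E)$, then $u\mapsto f_u|_I$ is bounded below on $\mathcal H_\varepsilon(E)$.*

**Proof.** By (2.1), the operator $u\mapsto f_u(t\,\cdot)|_I$ has norm $O(e^{-(t-1)\varepsilon})$. For $t>1$ it factors through $\mathcal H_{t\varepsilon}$, and so is compact. The integral in (1.2) is therefore a norm-convergent integral of compact operators. It is also bounded and linear in $r$. By dominated convergence, $\Theta_u(z+\xi)$ has a limit in $L^2(I)$ as $\xi\downarrow0$. This proves (a).

For $z\in I$ we have
$$
\operatorname{Re}\frac1{K_0z}=\frac{\varepsilon}{K_0|z|^2}>\varepsilon
$$
by (2.2). Hence, for $K$ near $K_0$ and $z$ near $I$, the point $1/Kz$ stays in a half-plane $\operatorname{Re}\ge\alpha'>\varepsilon$. The operator in (b) thus factors through $\mathcal H_\alpha$ for any $\alpha\in(\varepsilon,\alpha')$, and is compact.

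Part (c) follows from these descriptions and 1.4. Part (d) is 1.6(A).

**2.2. Multiplicative sequences.** A sequence $v$ supported on $\mathcal P$ extends uniquely to a multiplicative sequence with $u_1=1$. Write this extension as $u=v+N(v)$, where $N(v)$ is supported outside $\mathcal P$.

**2.2.1. Lemma.** *Let $\alpha>0$ and $B\ge1$. If $|v_n|\le Be^{\alpha n}$ for all $n$, then*
$$
|N(v)_n|\le n^{\log_2B}e^{\alpha(n/2+2)}.\tag{2.3}
$$
*The map $N:\mathcal H_\varepsilon(\mathcal P)\to\mathcal H_\varepsilon$ is holomorphic, and its derivative at every point is compact.*

**Proof.** Let $n=n_1\cdots n_j$ be the factorization into powers of distinct primes, with $j\ge2$. Then $j\le\log_2n$ and $n_1+\dots+n_j\le n/2+2$. This gives (2.3); the case $n=1$ is trivial.

Each coordinate of $N(v)$ is a monomial in the coordinates of $v$. By (2.3), the series formed by these monomials converges in $\mathcal H_{2\varepsilon/3}$, uniformly on bounded subsets of $\mathcal H_\varepsilon(\mathcal P)$. Thus $N$ is holomorphic with values in $\mathcal H_{2\varepsilon/3}$, which embeds compactly in $\mathcal H_\varepsilon$.

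**2.3. Complex parameters.** Fix the following *discrete data*: the numbers $m,m^*$, the number of terms of $P$ and of $P^*$, and the exponent $j$ of the logarithm in each term. Let $\tau$ be the list of all remaining parameters in (1.4):
$$
\tau=(K,\ w,\ c,\ c^*,\ \lambda_j,\ \mu_j,\ \lambda_j^*,\ \mu_j^*,\ \text{the numbers }b,\rho\text{ in }P\text{ and }P^*).
$$
We treat them as independent complex variables, subject only to $\sum\lambda_j=\sum\lambda_j^*=1$.

Let $\mathcal Z$ be the set of triples $(\tau,v,v^*)$, with $v,v^*\in\mathcal H_\varepsilon(\mathcal P)$, such that the multiplicative extensions $u,u^*$ satisfy both relations (1.4) in $L^2(I)$. Call a point of $\mathcal Z$ a *base point* if its $\lambda_j,\lambda_j^*$ are positive and its $K=K_0$ is positive and satisfies (2.2). We consider $\mathcal Z$ only near base points, where these relations make sense by 2.1.1.

By Proposition 1.5, every Eulerian solution gives a base point for suitable discrete data and sufficiently small $\varepsilon,\ell$.

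**2.4. Proposition.** *Near a base point, $\mathcal Z$ is an analytic subset of a finite-dimensional complex submanifold of the space of triples.*

**Proof.** Let $\Phi(\tau,v,v^*)\in L^2(I)^2$ be the pair of differences between the two sides of (1.4). By 2.1.1 and 2.2.1, $\Phi$ is holomorphic. Its derivative in $(v,v^*)$ is the operator
$$
(\dot v,\dot v^*)\mapsto(f_{\dot v}|_I,\ f_{\dot v^*}|_I)
$$
plus a compact operator. The displayed operator is bounded below, because $D^+(\mathcal P)=0$. The variable $\tau$ is finite-dimensional. Hence the full derivative of $\Phi$ at the base point has finite-dimensional kernel and closed range.

Let $\operatorname{pr}$ be the orthogonal projection onto this range. By the implicit function theorem, the equation $\operatorname{pr}\circ\,\Phi=0$ defines locally a finite-dimensional complex manifold. On it, $\mathcal Z$ is the common zero set of the holomorphic functions $\langle\Phi,\xi\rangle$, $\xi\in L^2(I)^2$. The common zero set of any family of holomorphic functions is analytic [Ch].

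## 3. Complex conductors and countability

The points of $\mathcal Z$ need not come from Dirichlet series: a priori their coefficients may grow exponentially. We must therefore work with (1.4) directly.

**3.1. Proposition.** *At every point of $\mathcal Z$ sufficiently close to a base point, $K$ is real.*

**Proof.** By (2.2), we may assume that $\operatorname{Re}K>\varepsilon^2|K|^2$. Suppose that $\operatorname{Im}K>0$; the case $\operatorname{Im}K<0$ is its mirror image. Let $\alpha\in[0,\varepsilon]$ be the least number such that both $f_u$ and $f_{u^*}$ converge for $\operatorname{Re}z>\alpha$.

*Step 1: continuation of the relations.* The difference between the two sides of either relation (1.4) is holomorphic immediately to the right of $I$, and has boundary value zero in $L^2(I)$. Its extension by zero across the interior of $I$ is holomorphic by Morera's theorem. So the difference vanishes. By analytic continuation, (1.4) holds on the whole convex set
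$$
\{\operatorname{Re}z>\alpha\}\cap\{\operatorname{Re}(1/Kz)>\alpha\}.
$$

*Step 2: $\alpha=0$.* Suppose that $\alpha>0$. Then
$$
\operatorname{Re}\frac1{K\alpha}=\frac{\operatorname{Re}K}{|K|^2\alpha}>\frac{\varepsilon^2}\alpha\ge\alpha .
$$
Thus the right-hand side of the first relation continues $\Theta_u$ to a disc centred at $z=\alpha$. If $z$ is sufficiently close to $\alpha$, the ray $\{tz:t\ge1\}$ stays in the union of this disc and the half-plane $\operatorname{Re}z>\alpha$. Formula (1.3) then continues $f_u$ to a neighbourhood of $\alpha$.

By (2.3), applied with any exponent larger than $\alpha$, the series $f_{N(v)}$ converges for $\operatorname{Re}z>\alpha/2$. Hence $f_v=f_u-f_{N(v)}$ is regular at $\alpha$. By Fabry's theorem, its abscissa of convergence is smaller than $\alpha$, and so is that of $f_u$. The second relation gives the same conclusion for $f_{u^*}$. This contradicts the definition of $\alpha$.

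*Step 3: polynomial growth.* For $0<x\le1$, consider the segment
$$
Y_x=\{x+iy:\ -1-2\pi\le y\le-1\}.
$$
On it, $\operatorname{Re}(Kz)\ge\operatorname{Im}K>0$. Hence $1/Kz$ stays in a compact subset of the right half-plane that does not depend on $x$. By (1.4), $\Theta_u$ is bounded on $Y_x$ uniformly in $x$.

The segment $Y_x$ is a full period of $f_u$. Parseval's identity, (1.2) and (2.1) therefore give
$$
\|u\|_x\le C+2\int_1^\infty|r(t)|\,\|u\|_{tx}\frac{dt}t\qquad(0<x\le1).\tag{3.1}
$$
Choose $\sigma>\sigma_0$ so large that $2\int_1^\infty|r(t)|t^{-\sigma}dt/t\le1/2$. For $0<x_0\le1$, the quantity
$$
A(x_0)=\sup_{x\ge x_0}x^\sigma\|u\|_x
$$
is finite. By (3.1),
$$
A(x_0)\le\max\big(A(1),\ C+A(x_0)/2\big).
$$
So $A(x_0)$ is bounded as $x_0\to0$. Taking $x=1/n$, we get $u_n=O(n^\sigma)$.

The same argument applies to $u^*$. It follows from (1.2) that
$$
\Theta^*_{u^*}(z)=O\big((\operatorname{Re}z)^{-\sigma'}\big)\tag{3.2}
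$$
in the right half-plane, for some $\sigma'$.

*Step 4: the contradiction.* Put $\vartheta=\arg K\in(0,\pi/2)$. The right-hand side of the first relation (1.4) continues $\Theta_u$ to the rotated half-plane $|\arg z+\vartheta|<\pi/2$. Thus $\Theta_u$ is holomorphic on
$$
\mathcal D=\Big\{z\ne0:\ -\frac\pi2-\frac\vartheta2\le\arg z\le\frac\pi2-\frac\vartheta2\Big\}.
$$
On the part of $\mathcal D$ where $\arg z\le0$ and $|z|\ge1$, it grows at most polynomially, by (1.4) and (3.2). On the part where $\arg z\ge0$ and $|z|\ge1$, it decays exponentially in $|z|$, by 1.4.

For large $n$, apply 1.6(C) to $z^{-n}\Theta_u(z)$ on the half-plane obtained by translating $\mathcal D$ by $e^{-i\vartheta/2}$. We get $\Theta_u=0$. By (1.3), $f_u=0$, which is impossible since $u_1=1$.

**3.1.1. Corollary.** *The function $K$ is constant on $\mathcal Z$ in a neighbourhood of every base point.*

**Proof.** By Proposition 2.4, the germ of $\mathcal Z$ at the base point is a finite union of irreducible analytic germs. A holomorphic function on such a germ is either constant or has image containing an open subset of $\mathbf C$ [Ch]. Proposition 3.1 rules out the second possibility for $K$.

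**3.2. Theorem.** *(a) The conductors of all Eulerian solutions, with all possible gamma factors and root numbers, form a countable set.*

*(b) Fix $B>1$ and $m,m^*$, and let $(\lambda_j,\mu_j,\lambda_j^*,\mu_j^*,\omega)$ range over a compact set of values allowed in 1.1 and 1.2. Then the entire Eulerian solutions with $|a_n|,|a_n^*|\le Bn^B$ have only finitely many conductors in $[B^{-1},B]$.*

**Proof.** (a) Fix the discrete data of 2.3 and a positive integer $B$, and take $\varepsilon=\ell=1/(2B)$. Every Eulerian solution with these discrete data and $K<B$ gives a base point.

These base points form a subset of a separable metric space, and $K$ is locally constant on it by Corollary 3.1.1. By the Lindelöf property, $K$ takes only countably many values on this subset. There are only countably many choices of $B$ and of the discrete data.

(b) Suppose that there is a sequence of such solutions with distinct conductors. Choose $\varepsilon,\ell$ so that (2.2) holds for all $q\le B$. After passing to a subsequence, all parameters and all coefficients converge. The uniform polynomial bound shows that $v$ and $v^*$ converge in $\mathcal H_\varepsilon$.

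Since $\Phi$ is continuous, the limit is a base point. By Corollary 3.1.1, the conductors are eventually constant, a contradiction.

**3.3. Corollary.** *(a) The functions of degree two in the Selberg class have only countably many conductors. The conductor is constant in any family of such functions, parametrized by an interval, whose functional equation varies continuously.*

*(b) For all $\lambda>0$ outside a countable set, the Hecke group $G(\lambda)$ carries no modular form, of any weight and either sign, whose coefficients $(a_n)_{n\ge1}$ are multiplicative with $a_1=1$ and have polynomial growth.*

**Proof.** Combine Theorem 3.2(a) with 1.3. For the second assertion of (a), note that a continuous real function on an interval with countable image is constant.

## 4. Partial Euler products

**4.1. Notation.** Let $S$ be a finite set of primes, and put
$$
M=\prod_{p\in S}p,\qquad \delta=\frac{\varphi(M)}M=\prod_{p\in S}\Big(1-\frac1p\Big).
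$$
Fix $q,\gamma,\gamma^*$ and two Dirichlet series
$$
F_S=\sum_dc_dd^{-s},\qquad F_S^*=\sum_dc_d^*d^{-s}.
$$
Here $d$ runs over products of primes in $S$, the coefficients have polynomial growth, and $c_1=c_1^*=1$. The main example is a product of Euler factors over $S$.

Denote by $V$ the vector space of entire solutions with $\omega=1$ of the form
$$
F=F_S\cdot\sum_{(n,M)=1}a_nn^{-s},\qquad F^*=F_S^*\cdot\sum_{(n,M)=1}a^*_nn^{-s}.
$$

**4.2. Theorem.** *(a) If $q\delta^2<4$, then $\dim V<\infty$.*

*(b) If $q\delta^2>4$ and $\gamma=\gamma^*=\Gamma(s+\frac{k-1}2)$ with $k>0$, then $\dim V=\infty$. If moreover $F_S=F_S^*$, then each of the two subspaces $F^*=\pm F$ is infinite-dimensional.*

For empty $S$, this is Hecke's dichotomy.

**Proof of (a).** Since $K\pi^2\delta^2<1$, we can choose $\ell>\pi\delta$ and $\varepsilon>0$ satisfying (2.2) with $K_0=K$. Let $E$ be the set of positive integers prime to $M$, so that $D^+(E)=\delta$. Let $v,v^*$ now denote the restrictions of $u,u^*$ to $E$. Then
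$$
f_u(z)=f_v(z)+\sum_{d\ge2}c_dd^\kappa f_v(dz).
$$
As in 2.1.1(a), the sum over $d\ge2$ is a compact perturbation.

By Lemma 2.1.1, the relations (1.4) on $I$ now say that $(v,v^*)\in\mathcal H_\varepsilon(E)^2$ is annihilated by the sum of an operator bounded below and a compact operator. The kernel of such a sum is finite-dimensional.

Part (b) is proved in 4.3–4.6.

**4.3. Weighted spaces.** We now have $K\pi^2\delta^2>1$ and $\kappa=(k-1)/2$. Choose $\eta\in(0,1)$ and $\ell,\ell'$ with
$$
\sqrt{(1+\eta)/K}<\ell<\ell'<\pi\delta ,
$$
and put
$$
\nu=(1+\eta)\max\Big(\frac12,\ \frac1{K\ell^2}\Big)<1.
$$
Let $\beta$ be a large parameter. *In what follows, the constants $C$ do not depend on $\beta$.*

Put
$$
dm=x^{k-2}dx\,dy,\qquad D(z)=\frac{x}{\max(1,K|z|^2)},\qquad (Wg)(z)=(\sqrt Kz)^{-k}g\Big(\frac1{Kz}\Big).
$$
We use two norms, the second for functions of period $2\pi i$:
$$
\|g\|^2=\int_{x>0}|g|^2D^{2\beta}dm,\qquad \|g\|_{\rm per}^2=\int_{x>0,\ |y|<\pi}|g|^2x^{2\beta}dm .
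$$
Since $D(1/Kz)=D(z)$, the involution $W$ is an isometry for the first norm. Let $\mathcal B$ be the Hilbert space of holomorphic functions with $\|g\|<\infty$.

Summing over periods and using $D\le x/\max(1,Ky^2)$, we get, for periodic $g$,
$$
\|g\|\le C\|g\|_{\rm per},\qquad \|g\cdot1_{|y|\ge\ell}\|\le C(K\ell^2)^{-\beta}\|g\|_{\rm per}.\tag{4.1}
$$

Let $\mathcal E$ be the Hilbert space of series $H=\sum h_ne^{-nz}$, over $n\ge1$ prime to $M$, with finite norm
$$
\|H\|_{\rm per}^2=2\pi\,\Gamma(2\beta+k-1)\sum_n|h_n|^2(2n)^{1-k-2\beta}.
$$
Put $LH(z)=\sum_dc_dd^\kappa H(dz)$, and define $L^*$ similarly using $c_d^*$. The function $H(dz)$ has norm $d^{-\beta-\kappa}\|H\|_{\rm per}$. Hence, for large $\beta$,
$$
\|LH-H\|_{\rm per}\le C2^{-\beta}\|H\|_{\rm per},\tag{4.2}
$$
and the same holds for $L^*$.

Define
$$
T:\mathcal E^2\to\mathcal B,\qquad T(H,H^*)=LH+WL^*H^* .
$$
If $T(H,H^*)=0$, then $f=LH$ and $g=-L^*H^*$ have coefficients of polynomial growth and no constant terms, and $f=Wg$. The Mellin transforms of $f$ and $g$ give an element of $V$, by Hecke's argument [He]. This embeds $\operatorname{Ker}T$ in $V$. It remains to show that $\operatorname{Ker}T$ is infinite-dimensional for large $\beta$.

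**4.4. Lemma.** *There is a linear operator $J$, independent of $\beta$ and defined on functions $g$ supported in $|y|\le\ell'$, with the following properties.*

*(a) $Jg$ has period $2\pi i$, and only frequencies prime to $M$ occur in its Fourier series in $y$.*

*(b) $Jg=g$ for $|y|\le\ell'$.*

*(c) On each period, $Jg$ is a fixed finite linear combination of vertical translates of functions $\chi_i(y)g$, with smooth $\chi_i$. In particular, $\|Jg\|_{\rm per}^2\le C\int|g|^2x^{2\beta}dm$.*

**Proof.** Take a finite smooth partition of unity $\{\chi_i\}$ on $[-\ell',\ell']$. We require each $\chi_i$ to be supported in an interval $Y_i$ that meets $[-\ell',\ell']$ and has length less than $2\pi\delta-2\ell'$.

The integers $j$ for which $Y_i+2\pi j/M$ meets $[-\ell',\ell']$ are consecutive and include $0$. There are at most $\varphi(M)$ of them. By the invertibility of a Vandermonde matrix, there is a function
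$$
t_i(j)=\sum_{a\in(\mathbf Z/M)^\times}t_{i,a}\,e^{2\pi\sqrt{-1}\,aj/M}
$$
that equals $1$ at $j=0$ and vanishes at the other integers of this set. Put
$$
Jg(x,y)=\sum_i\sum_{j\in\mathbf Z}t_i(j)\,(\chi_ig)\Big(x,\ y-\frac{2\pi j}M\Big).
$$
Properties (b) and (c) are immediate. In the $n$-th Fourier coefficient, the sum over $j$ modulo $M$ vanishes unless $n$ is one of the classes $a$. This gives (a).

**4.5. An approximate inverse.** Let $\mathsf P$ be the orthogonal projection, for $\|\cdot\|_{\rm per}$, onto the periodic holomorphic functions. It commutes with vertical translations, so $\mathsf PJg\in\mathcal E$.

We use Hörmander's estimate [Hö] on the half-cylinder. For a smooth weight $\phi$ with $\phi_{z\bar z}>0$, the equation $\bar\partial U=G$ has a solution satisfying
$$
\int|U|^2e^{-\phi}\le\int\frac{|G|^2e^{-\phi}}{\phi_{z\bar z}},
$$
provided that the right-hand side is finite. With $\phi=-(2\beta+k-2)\log x$, this gives, for smooth periodic $G$ of finite norm,
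$$
\|G-\mathsf PG\|_{\rm per}\le C\|x\,\bar\partial G\|_{\rm per}.\tag{4.3}
$$

Choose a smooth function $\chi$ of $|z|$, with values in $[0,1]$, such that
$$
\chi(z)+\chi(1/Kz)=1,\qquad \chi(z)=0\ \text{ for }K|z|^2\ge1+\eta .
$$
On its support, $|y|<\ell$ and $x\le(1+\eta)D(z)$. Every $h\in\mathcal B$ satisfies
$$
h=\chi h+W(\chi Wh).\tag{4.4}
$$
Define $\Pi:\mathcal B\to\mathcal E^2$ by
$$
\Pi h=\big(\mathsf PJ(\chi h),\ \mathsf PJ(\chi Wh)\big).
$$
By Lemma 4.4(c), $\|\Pi\|\le C(1+\eta)^\beta$.

**4.5.1. Lemma.** *We have $T\Pi=1+A+A'$, where $\|A\|\le C\nu^\beta$ and $A'$ is compact.*

**Proof.** Put $G=J(\chi h)$, so that $\|G\|_{\rm per}\le C(1+\eta)^\beta\|h\|$. Write
$$
L\mathsf PG-\chi h=(L-1)\mathsf PG+(G-\chi h)+(\mathsf PG-G).
$$
By (4.1) and (4.2), the first term has norm at most $C\nu^\beta\|h\|$. The second term vanishes for $|y|\le\ell$ and equals $G$ elsewhere, so (4.1) gives the same bound for it.

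The third term is a compact operator applied to $h$. Indeed, let $h_n\to0$ weakly in $\mathcal B$. Then $h_n$ is bounded in norm and tends to zero locally uniformly. The corresponding $\bar\partial G_n$ are combinations of translates of $h_n\bar\partial(\chi_i\chi)$. They are bounded in $\|\cdot\|_{\rm per}$, are supported where $x\le\ell$, and tend to zero locally uniformly for $x>0$. The extra factor $x$ makes the contribution of small $x$ uniformly small, so $\|x\bar\partial G_n\|_{\rm per}\to0$. Now apply (4.3) and (4.1).

Treat $L^*\mathsf PJ(\chi Wh)-\chi Wh$ in the same way, apply $W$ to it, and add the two expressions. By (4.4), the sum is $T\Pi h-h$. Projecting each term orthogonally onto $\mathcal B$ completes the proof.

**4.6. End of the proof.** Take $\beta$ so large that $\|A\|\le1/2$, and put $\Pi'=\Pi(1+A)^{-1}$. Then $T\Pi'-1$ is compact, so $T$ has closed range of finite codimension.

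Suppose that $\operatorname{Ker}T$ is finite-dimensional. Then $T$ is Fredholm, and $\Pi'T-1$ is compact as well. Hence every weakly null sequence $\xi_n\in\mathcal E^2$ satisfies
$$
\limsup\|\xi_n\|\le C(1+\eta)^\beta\limsup\|T\xi_n\|.\tag{4.5}
$$

Let $\psi(y)$ be a non-zero smooth function supported in $(\ell,\ell')$. Then $\Psi=J\psi$ is a non-zero periodic function of $y$ that vanishes for $|y|\le\ell$. Let $G_n$ be the function $\Psi(y)e^{-nMz}$, normalized so that $\|G_n\|_{\rm per}=1$.

The frequencies of $G_n$ are prime to $M$. The sequence $G_n$ is weakly null, and $\|x\bar\partial G_n\|_{\rm per}\to0$. By (4.3), $H_n=\mathsf PG_n\in\mathcal E$ differs from $G_n$ by $o(1)$. Therefore (4.1) and (4.2) give
$$
\limsup\|LH_n\|\le C2^{-\beta}+C(K\ell^2)^{-\beta}.
$$
Taking $\xi_n=(H_n,0)$ in (4.5), we obtain $1\le C\nu^\beta$. This is false for large $\beta$.

Finally, suppose that $F_S=F_S^*$. Then $T$ and $\Pi$ intertwine $W$ with the exchange of $H$ and $H^*$, and the operators $A,A'$ commute with $W$. The argument therefore applies on each of the two eigenspaces, with $\xi_n=(H_n,\pm H_n)$. This completes the proof of Theorem 4.2.

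**4.7. Corollary.** *(a) If $q\delta^2<4$, only finitely many entire functions of degree two in $\mathcal S$ have conductor $q$, a given gamma factor, and given Euler factors at the primes of $S$.*

*(b) Let $f$ be a holomorphic cuspidal newform of level $N$, and suppose that $N\delta^2>4$. For every $n_0$, there is an entire solution with the same functional equation as $L(s,f)$, the same Euler factors at $S$ and the same first $n_0$ coefficients, which does not come from a modular form on $\Gamma_1(N)$. If $f$ has trivial character, one can take $F^*=F$.*

**Proof.** Distinct functions in $\mathcal S$ are linearly independent over $\mathbf C$ [KMP]. Hence (a) follows from Theorem 4.2(a), after absorbing the root number into $F^*$.

For (b), absorb the root number in the same way. The elements of $V$ whose first $n_0$ coefficients vanish form an infinite-dimensional space, while the modular forms of given weight and level form a finite-dimensional one. Add a suitable such element to the pair defined by $f$. For trivial character, use the last assertion of Theorem 4.2(b).

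**4.8. Consequences for converse theorems.** By Corollary 4.7(b), the Euler factors at $S$ and a single functional equation can characterize a newform of level $N$ only if $\delta\le2/\sqrt N$. By Mertens' theorem, this forces
$$
\#S\ge\exp\Big(\big(\tfrac12e^{-\gamma_0}+o(1)\big)\sqrt N\Big),
$$
where $\gamma_0$ is Euler's constant. In particular, no fixed finite set of primes works at all levels.

For example, the factor at $2$ cannot suffice beyond level $16$, and the factors at $2$ and $3$ cannot suffice beyond level $36$. The converse theorems of [Z] use $S=\{2,3\}$ at level $32$ and $S=\{2,3,5\}$ at level $36$, in agreement with these bounds.
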